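\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\K}{\mathbf K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dep}{depth}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}

\title{A one-ended finitely presented group\\ whose Green series is algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a torsion-free, one-ended, finitely presented group with a finite symmetric generating set whose Green series (or cogrowth series) is algebraic. Thus, even for finitely presented groups, algebraicity forces neither virtual freeness nor a splitting over a finite subgroup. The series is chosen first. The group is then fitted to it, one coefficient at a time, by a program encoded in its own presentation.
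\end{abstract}

Let $G$ be a group with a finite symmetric generating set $S$. Its Green series is
\[ \Gamma(z)=\sum_{m\ge0}\Gamma_m z^m,\qquad \Gamma_m=\#\{(s_1,\dots,s_m)\in S^m\mid s_1\cdots s_m=1\}. \]
One would like to read the structure of $G$ from the nature of this series. Three classes of groups are known to give tame series for every $S$.
\begin{itemize}[leftmargin=8mm]
\item Finite groups give rational series, and no other group does \cite{Ko}.
\item Virtually free groups give algebraic series, by the work of Muller and Schupp \cite{MS} and the Chomsky--Sch\"utzenberger theorem.
\item Groups that are virtually $F_m\times\Z^n$ give diagonals of rational series \cite{Bi}.
\end{itemize}
A folklore conjecture asserts that only virtually free groups have an algebraic Green series. It is recorded as an open problem by Bodart \cite{Bo} and by Aggarwal, Elder and Rechnitzer \cite{AER}. Several results support it.
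\begin{itemize}[leftmargin=8mm]
\item The series is $D$-finite but transcendental for $\la a_1,\dots,a_k\mid a_1^{p_1}=\dots=a_k^{p_k}\ra$, where $k,p_i\ge2$ \cite{AER}.
\item It is never $D$-finite for amenable groups of superpolynomial growth \cite{BM}.
\item It fails to be $D$-finite for suitable generating multisets of groups containing $F_2\times F_2$ \cite{GP}, and of a virtually nilpotent group \cite{Bo}.
\end{itemize}
We show that the conjecture fails within the class of finitely presented groups, and that it fails for a group with no splitting over a finite subgroup.

\begin{thm}\label{thm:main}
There is a torsion-free, one-ended, finitely presented group $G$, containing $F_2\times F_2$, with a finite symmetric generating set whose Green series is algebraic.
\end{thm}

Together with the result of Garrabrant and Pak just quoted, this gives:

\begin{cor}
A finitely presented group can have an algebraic Green series for one generating set, and a Green series that is not $D$-finite for another generating multiset.
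\end{cor}

The group is an HNN extension $G=\la K,k\mid[k,L]=1\ra$. Placing a new word $w$ of length $n$ in $L$ raises $\Gamma_{2n+2}$ by $4n+4$, and we add as many words as are needed to reach a prescribed algebraic series. There are two difficulties. First, coefficients can only be raised, so the consequences of the earlier relations must never overshoot the target. Second, $L$ must be finitely generated, and the machinery that achieves this creates closed paths of its own. We make these paths sparse, and we let the program that chooses the words count them, using Kleene's recursion theorem.

Computation has been encoded in groups before in order to make Green series complicated \cite{GP,PS,BO}. Here it serves the opposite purpose. Return probabilities were prescribed up to coarse equivalence in \cite{BZ}, and the effect of long random relators on the cogrowth rate was estimated in \cite{Ol}. We also borrow Higman's benign subgroups \cite{Hi}, the Rips construction \cite{Ri} in a square-complex form (compare \cite{Wi}), rounding in the style of Beck and Fiala \cite{BF}, and Banach algebras of the type used in \cite{CNW}.

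\section{A group for each program}\label{sec:group}

We use standard facts on square complexes \cite{Wi2}. Such a complex is nonpositively curved if its links have no cycle shorter than $4$. In the universal cover, an edge path is geodesic if and only if it crosses no wall twice. The interval $[y,y']$ spanned by the geodesics from $y$ to $y'$ is convex, and each vertex has a unique nearest point, its \emph{gate}, in a convex subcomplex. A local isometry lifts to a convex embedding.

Fix $q=100$, a sufficiently small power $\rho_0$ of $1/2$, and $N=\rho_0^{-20q}$. Then fix an integer $p_0$ that is sufficiently large in terms of $\rho_0$.

\subsection{Tuning words}
Let $X=X_0\sqcup\dots\sqcup X_q$, where each $X_i$ consists of two copies of $[N]=\{1,\dots,N\}$. For $u\in[N]^l$, let $u^{(i)}$ be the word spelling $u$ alternately in the first and second copy in $X_i$. A word is \emph{pure} if it is a subword of some $u^{(i)}$ or of its inverse. Every word over $X^{\pm}$ splits uniquely into maximal pure \emph{factors}.

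Let $n=ql+r$ with $0\le r<q\le l$, and let $\bar u$ be the prefix of $u$ of length $r$. The \emph{tuning word} of length $n$ and \emph{code} $u$ is
\[ w=u^{(1)}\,u^{(2)}\,\bar u^{(0)}\,u^{(3)}\cdots u^{(q)}. \]
Let $e$ be a program, and $W$ the set of tuning words that it prints, ignoring any word whose code has already appeared. Fold the bouquet of these words to get a graph $\Wc$ with base point $o$. Only first and last factors fold, so $\Wc$ consists of two trees rooted at $o$, joined by one long arc for each word. The \emph{depth} of a point is its distance to $o$. Two properties are immediate.
\begin{itemize}[leftmargin=12mm]
\item[(W1)] At any vertex, a letter of $X$ labels at most one edge, incoming or outgoing.
\item[(W2)] A reduced path with at least five factors is determined by its label, because it contains a whole factor $(u^{(i)})^{\pm1}$ with $1<i<q$.
\end{itemize}
Set $\nu(o)=2$. When a word $w$ is printed, give each new vertex and edge a \emph{stamp} $\nu$: an unused integer greater than $2|w|$ and than the running time so far.

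\subsection{Two machines}
Consider the free groups $P_0=F(\alpha,\beta,\sigma,\theta_x)$ and $P_1=F(\alpha,\gamma,\sigma_x)$, where $x$ runs over $X$. Number the pairs $(x,\pm)$ by distinct positive integers $\iota(x,\pm)$. Let $h$ be an end of an edge $f$ of $\Wc$, with label $x$, at the vertex $v$. If $h$ is the initial end, give it the sign $+$ and put $a(h)=2\nu(f)$. Otherwise give it the sign $-$ and put $a(h)=2\nu(f)+1$. As $h$ varies, the elements
\[ \beta^{\iota(x,\pm)}\theta_x^{\nu(f)}\sigma^{\nu(v)}\alpha^{-a(h)}\qquad\text{and}\qquad \gamma^{\nu(v)}\sigma_x^{\nu(f)}\alpha^{-a(h)} \]
generate subgroups $L_0\le P_0$ and $L_1\le P_1$. In their folded graphs, the segments labelled by powers of $\sigma$ or $\sigma_x$ do not fold, by (W1). Since stamps exceed running times, membership in $L_i$ is decidable, uniformly in $e$.

\begin{lemma}\label{lem:machine}
For $i=0,1$, one can compute from $e$ a finite nonpositively curved square complex $M_i$ with one vertex, such that:
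\begin{enumerate}[label={\normalfont(\alph*)},leftmargin=8mm]
\item the letters of $P_i$ are edges of $M_i$, and no two of them form a corner of a square;
\item some connected cover $\Mc_i$ has finitely generated fundamental group, and in it the $P_i$-orbit of the base point is the Schreier graph of $L_i$.
\end{enumerate}
The cover, and this orbit inside it, are computable from $e$.
\end{lemma}

\begin{proof}
The doubles $P_i*_{L_i}\bar P_i$ have solvable word problem, uniformly in $e$ and $i$. By the usual HNN construction, the free product of all of them embeds, with decidable membership, in a finitely generated group with solvable word problem. Any such group embeds without distortion in a finitely presented group with solvable word problem \cite{BORS}. So one finitely presented group $Q$ with solvable word problem contains all the doubles, with decidable membership.

Map $P_i$ to $Q\times Q$ by $a\mapsto(a,\bar a)$. The preimage of the diagonal is $L_i$. The cosets of the diagonal are indexed by $Q$, and the $P_i$-orbit of the trivial coset is the decidable set $\{a^{-1}\bar a\}$.

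Choose a finite presentation of $Q\times Q$, with reduced nonempty relators, whose generators include the letters of $P_i$. Add letters $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_m$. Let $R$ run over the relators and the words $a^{\pm1}\xi_ja^{\mp1}$, $a^{\pm1}\eta_ja^{\mp1}$, with $a$ an old generator. For large $m$ we can give each $R$ its own pair $(\xi,\eta)=(\xi_j,\eta_{j'})$. Build $M_i$ by attaching, for each $R$, a row of $|R|+2$ squares expressing
\[ \eta^{-1}(\xi R\,\xi)\,\eta=\xi^{|R|+2}. \]
The inner rungs are new edges. In the link, the four corners of all these rectangles form a simple bipartite graph between the $\xi$'s and the $\eta$'s. Every other boundary vertex gives a path of length $2$, which never joins a $\xi$ to an $\eta$. So $M_i$ is nonpositively curved and satisfies (a).

The subgroup $\la\xi_j,\eta_j\ra$ contains every $R$, so it is the kernel of $\pi_1M_i\to Q\times Q$. The preimage of the diagonal is therefore finitely generated, and it defines $\Mc_i$.
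\end{proof}

\subsection{The group}
Glue $M_0$ and $M_1$ along $\alpha$. Add the edges $x\in X$, two edges $\delta,\delta'$, and the tori
\[ [\sigma,\sigma_x],\qquad[x,\sigma_x],\qquad[x,\theta_x]\qquad(x\in X). \]
Finally wedge on a product of two figure-eights. The result $\K_0$ is nonpositively curved, by Lemma \ref{lem:machine}(a). No edge spans squares with two different letters of $X$.

We build a complex $\Cc_0$ over $\K_0$. A \emph{block} is a copy of the Cayley complex of $\la\sigma\ra\times F(\sigma_x:x\in X)$, the product of a vertical line and a horizontal tree.
\begin{enumerate}[label=(\arabic*),leftmargin=8mm]
\item Glue $\Mc_0$ and $\Mc_1$ along the $\alpha$-line through their base points.
\item For each vertex $v$ of $\Wc$, attach a block along the horizontal tree of $\Mc_1$ through $\gamma^{\nu(v)}$ and along the vertical lines of $\Mc_0$ through the points $\alpha^{a(h)}$, for $h$ at $v$. Identify $v$ with the point $\gamma^{\nu(v)}\sigma^{-\nu(v)}$ of this block. Then
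\[ v\,\sigma_x^{\nu(f)}=\beta^{\iota(x,\pm)}\theta_x^{\nu(f)}\qquad\text{for each end $h$ at $v$.} \]
\item At each remaining point $\alpha^j$, attach a block along its vertical line and horizontal tree. At each remaining point $\beta^{\iota(x,\pm)}\theta_x^j$, attach a block along its vertical line.
\item The $\theta_x$-line through $\beta^{\iota(x,\pm)}$ and the $\sigma_x$-lines crossing it form a tree. Complete it with new hanging branches to a Cayley tree $T_{x,\pm}$ of $F(\sigma_x,\theta_x)$. Join corresponding points of $T_{x,+}$ and $T_{x,-}$ by $x$-edges and fill in the squares. We call this product a \emph{strip}.
\end{enumerate}
The displayed identity shows that $\Wc$ embeds in $\Cc_0$. The $X$-edges at a vertex of $\Wc$ are exactly its edges in $\Wc$, and any other vertex meets at most one $X$-edge.

The map $\Cc_0\to\K_0$ is a local isometry. It is locally injective by (W1). A corner of $M_i$ involves an edge found only in the cover $\Mc_i$. A vertex meeting both $\sigma$ and $\sigma_x$ lies in a block, and every $x$-edge lies in a strip. Moreover $\pi_1\Cc_0$ is finitely generated: blocks are simply connected and attached along connected sets, and each of the finitely many strips adds one generator.

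Let $p$ be the least power of $2$ exceeding both $p_0$ and the number of cells of $\K_0$. Subdivide every edge outside $X$ into $p$ edges, and the squares accordingly. Cells of $\K_0$ are now called \emph{old}, and the subdivided $1$-skeleton of $\K_0$ is the \emph{skeleton}. Identify all vertices of the skeleton. This gives a nonpositively curved complex $\K$, whose universal cover is a tree of \emph{sheets}, each a subdivided copy of $\widetilde\K_0$. The edges of the skeleton and their inverses form a generating set $S_K$ of $K=\pi_1\K$. An edge parallel to some $x\in X$ is \emph{heavy} and carries the letter $x$. The other edges are \emph{light}. We use the same terms for walls.

Subdivide $\Cc_0$ in the same way, and let $s_0$ be a middle piece of $\alpha$. At the base point of $\Mc_0$, attach a finite tree of subdivided $\delta$- and $\delta'$-edges. For each light edge $s$ of the skeleton, attach circles labelled $s^p$ and $(ss_0)^p$. Each circle gets its own leaf, chosen so that $s$ is not a piece of the edge leading there. This creates no corner of a square, so the resulting map $\Cc\to\K$ is still a local isometry. Define
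\[ L=\pi_1(\Cc,o)\le K,\qquad G=\la K,k\mid[k,L]=1\ra,\qquad S=S_K\cup\{k^{\pm1}\},\qquad d=|S|/2\le p^2. \]

\begin{lemma}\label{lem:group}
The group $G$ is finitely presented, torsion-free and one-ended, and it contains $F_2\times F_2$.
\end{lemma}

\begin{proof}
As $L$ is finitely generated, only one-endedness needs proof. By Stallings' theorem, it suffices to show that every action on a tree with trivial edge stabilizers has a fixed vertex. The group $L\times\la k\ra$ has one. Hence $s$ and $ss_0$ are elliptic for each light generator $s$, so all these $s$ fix the unique vertex fixed by $s_0$. So does each $x\in X$, which commutes with $\sigma_x$. Then $L$ fixes it, and so does $k$.
\end{proof}

\subsection{Geodesics}
A path in $\Cc$ is \emph{geodesic} if its lifts to the universal cover are, and its \emph{label} is its image in $\K$. A \emph{loop} is a geodesic path from $o$ to $o$. By convexity, every geodesic representing an element of $L$ labels a loop. A \emph{detour} is a nontrivial geodesic path that meets $\Wc$ exactly in its endpoints.

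\begin{lemma}\label{lem:detour}\leavevmode
\begin{enumerate}[label={\normalfont(\alph*)},leftmargin=8mm]
\item A detour with an endpoint $v$ has length at least $p\,(\dep v+1)$.
\item A label containing a light edge belongs to at most three geodesic paths with both ends in $\Wc$.
\item There are $O(1)^j$ labels of detours of length $j$. The same holds for initial segments of detours, once the label of the next edge is given. The constant is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic that enters a hanging branch cannot return. Inside a block, a geodesic from one strip to another passes through a vertex of $\Wc$. Now follow a detour from $v$ as long as its label stays in the tori $[\sigma,\sigma_x]$ and $[x,\sigma_x]$. This segment crosses at most one strip, so it ends in the block of a vertex $v'$ equal or adjacent to $v$. Its endpoint must lie in $\Mc_0\cup\Mc_1$. Hence it has height $\nu(v')$, or horizontal position $\sigma_x^{\nu(f)}$ for an edge $f$ at $v'$. These stamps exceed $\dep v'+1$, which gives (a). They are read from the label and leave at most three choices for $v'$. Applying this to the first detour of a path gives (b).

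A piece of a detour of length less than $p$ has at most one heavy edge, so it meets a bounded number of old cells and circles. There are thus at most $p^{O(1+j/p)}4^j$ labels of length $j$, which is enough when $j\ge p$. An initial segment of length $j<p$ starts at an old vertex and crosses no light old wall completely. The light old walls involved therefore pass through the old cell containing its endpoint. They also determine the letter of the heavy edge, if there is one. This leaves $O(4^j)$ choices.
\end{proof}

From now on we assume that $e$ prints its words in order of length, and that all have length at least $p$. Let $r_n$ be the number of length $n$. By Lemma \ref{lem:detour}(a), shortest paths in $\Cc$ from $o$ to points of $\Wc$ stay in $\Wc$, and nontrivial loops have length at least $p$.

By Britton's lemma, a trivial cyclic word involving $k$ has two \emph{pinches} $k^{\pm1}\ell k^{\mp1}$, with disjoint inner words representing elements $\ell\in L$. It follows that the Cayley graph of $G$ has girth $2p+2$. It is also bipartite, since all defining relators have even length.

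\begin{lemma}\label{lem:compute}
Given $e$, $n$ and the words of $W$ shorter than $n$, one can list the trivial words over $S$ of length at most $2n+2$, except for the $(4n+4)\,r_n$ cyclic rotations of the words $k^{\pm1}wk^{\mp1}w^{-1}$ with $w\in W$ and $|w|=n$.
\end{lemma}

\begin{proof}
The shorter pinch has an inner word of length at most $n$. If it represents a tuning word of length $n$ or its inverse, we are in the excluded case. So it suffices to recognize all other loops of length at most $n$.

By Lemma \ref{lem:machine} we can follow a given label in $\Cc$, with one difficulty. At a point of the $\sigma_x$-line through $v$, at distance $a$ from $v$, we must know whether $v$ will ever receive an edge labelled $x$. We use only the edges already given and those of stamp at most $a+n$, which we find by running $e$ for that many steps.

Suppose a loop of length at most $n$ crosses a strip that we have overlooked. Call a vertex or edge \emph{late} if it is created by a word of length at least $n$. The overlooked edge is late, so it has a late endpoint, at which all stamps exceed $2n$. In the block of this vertex, the loop is too far from $\Mc_0\cup\Mc_1$ to reach it. It must therefore pass through the vertex and cross another strip. Continuing in both directions, we see that it follows a reduced path in $\Wc$ through the midpoint of some $w\in W$ with $|w|\ge n$. This midpoint has depth $|w|/2$, so the loop is $w^{\pm1}$.
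\end{proof}

\section{Balanced words}\label{sec:balanced}

Let $\Gamma_g(z)$ count the words over $S$ representing $g$. As is usual for free products \cite{Wo}, we normalize by setting
\[ U(g)=\Gamma_g/\Gamma,\qquad \zeta=z\Gamma. \]
Killing all generators outside $X$ retracts $G$ onto $F(X)$. Hence $U(f)=\zeta^{|f|}(1+O(\zeta^2))$ for pure $f$. The correction factor can be exponentially large in $|f|$, and we need codes for which it is nearly the same.

\begin{lemma}\label{lem:local}
There is an absolute constant $C_1$ such that, if $hfh'$ is pure and $|f|\ge C_1j^2$, then
\[ \frac{U(hfh')\,U(f)}{U(hf)\,U(fh')}\equiv1\pmod{z^{j+1}}. \]
\end{lemma}

\begin{proof}
Say $hfh'$ is a word over $X_i^\pm$. In a reduced product of tuning words, at least half the letters lie outside $X_i^\pm$. By Lemma \ref{lem:detour}(a), a loop with at most $j$ edges not carrying a letter of $X_i$ therefore has length less than $C_2j$, for an absolute constant $C_2$.

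Take words representing $hfh'$ and $f$, with at most $j$ letters in excess in total, and project them to the tree of $F(X)$. All but $j$ vertices of the segment $f$ are visited at exactly one time by both paths. Take the first stretch of $C_2j+3$ consecutive such vertices, and cut both words at its middle.

We claim that each piece represents in $G$ the same element as in $F(X)$. No pinch contains the stretch, by the choice of $C_2$. So we can delete all letters $k^{\pm1}$ without changing the value of any piece. In $\widetilde\K$, the path must then cross the two heavy walls on either side of the cut, and it does so at consecutive steps. These walls touch at a single vertex, since no edge spans squares with two different heavy letters. This proves the claim.

Exchanging the second pieces now gives a length-preserving bijection with the corresponding pairs of words for $hf$ and $fh'$.
\end{proof}

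Let $\E$ denote the average over $u\in[N]^l$. By Lemma \ref{lem:local}, the following limit exists coefficientwise, and its coefficient of order $j$ can be computed from pure words of length $O(j^2)$. It defines a new variable $t=z+O(z^3)$:
\[ \log\frac t\zeta=\lim_{l\to\infty}\frac1{ql}\,\E\sum_{i=1}^q\log\frac{U(u^{(i)})}{\zeta^l}. \qquad\text{Put}\quad \Phi(u)=\sum_{i=1}^q\log\frac{U(u^{(i)})}{t^l}=\sum_{j\ge1}\Phi_j(u)\,t^j. \]
View a code as a string of $l\log_2N$ bits. Let $\Delta_j$ be the largest change of $\Phi_j$ caused by flipping one bit, and let $B_j=(C_1j^2+2)\log_2N$.

\begin{defi*}
A code $u$ is \emph{balanced} if $|\Phi_j(u)-\E\Phi_j|\le2jB_j\Delta_j$ for all $j\le l^{1/3}$. A set of $r$ codes is \emph{spread} if each word $v$ occurs at each given position in at most $r\rho_0^{20|v|}$ of them.
\end{defi*}

\begin{lemma}\label{lem:codes}
Let $n\ge p$, $l=\lfloor n/q\rfloor$, and let $r$ be an integer with $\rho_0^{-n}\le r\le\rho_0^{-3n}$. There is a spread set of $r$ balanced codes of length $l$ avoiding any given $q\rho_0^{-3n}$ codes.
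\end{lemma}

\begin{proof}
A point $y$ of the cube $[0,1]^{l\log_2N}$ defines a product measure $\mathbb P_y$ on codes. Extend $\Phi_j$ to the cube by taking expectations. Give a positive weight $m_Z$ to each cylinder set $Z$, and put $\Psi(y)=\sum_Zm_Z\sqrt{\mathbb P_y(Z)}$.

Start at the centre of the cube. For $j=\lfloor l^{1/3}\rfloor,\dots,1$ in turn, move to a minimum of $\Psi$, keeping fixed $\Phi_1,\dots,\Phi_j$ and all coordinates that are already $0$ or $1$. We claim that at most $2jB_j$ coordinates then remain fractional.

Otherwise $m>2j$ of them lie in one residue class modulo $B_j$. By Lemma \ref{lem:local}, the functions $\Phi_1,\dots,\Phi_j$ are affine in these $m$ variables. So the Hessian of $\Psi$ in them is positive semidefinite on a subspace of dimension $m-j$. Direct differentiation shows that this Hessian is $H-2\operatorname{diag}H$, where $H$ is positive semidefinite with positive diagonal. Rescale so that $\operatorname{diag}H=I$. Then $H$ has trace $m$, so at most $m/2$ of its eigenvalues are at least $2$. Thus $m-j\le m/2$, a contradiction.

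Round the remaining coordinates one at a time without increasing $\Psi$, which is concave in each variable. After step $j$ at most $2jB_j$ coordinates have moved, so the final code is balanced. Since the weights were arbitrary, the minimax theorem gives a probability measure on balanced codes under which any word $v$ occurs at any given position with probability at most $N^{-|v|/2}=\rho_0^{10q|v|}$.

Draw $r$ independent samples. A repetition or a forbidden code has probability at most $(q+1)\rho_0^{10ql-6n}$. Each threshold $r\rho_0^{20|v|}$ exceeds $\rho_0^{-n/2}$ and six times the corresponding mean. By Chernoff's bound it is passed with probability at most $2^{-\rho_0^{-n/2}}$. A union bound concludes.
\end{proof}

\section{Estimating the Green series}\label{sec:estimate}

Put $\kappa=11/2$, $\epsilon=d\,p^{-100}$ and
\[ \omega_n(\rho)=\epsilon\,\left|\binom{\kappa}{n+1}\right|\,\rho^{-2n-2}\asymp\epsilon\,n^{-\kappa-1}\rho^{-2n-2}. \]
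Throughout this section we fix $\rho\in[\rho_0/2,2\rho_0]$ and assume:
\begin{itemize}[leftmargin=12mm]
\item[$(*)_\rho$] $W$ is finite, the codes of its words of each length are balanced and spread, and $r_n\le10^4\omega_n(\rho)$ for all $n$.
\end{itemize}
For $F=\sum F_jt^j$, write $|F|=\sum|F_j|t^j$ and
\[ \|F\|=|F_0|+C_0\sup_{j\ge1}j^\kappa\rho^j|F_j|, \]
where the absolute constant $C_0$ makes the norm submultiplicative. Dividing a multiple of $t^i$ by $t^i$ costs a factor at most $2\rho^{-i}$. All series of norm at most $1$ are dominated coefficientwise by a single series of norm $2$, so bounded factors can be pulled out of sums of nonnegative series.

Error terms are measured in this norm. Constants in $O(\cdot)$ are absolute, and those in $O_*(\cdot)$ may depend on $\rho_0$. None depends on $e$ or $p$. Define
\begin{equation}\label{eq:cY}
c=\frac{\Gamma-1}{2d\zeta}=\frac1{2d}\sum_{s\in S}U(s),\qquad Y=2d\,c\left(\frac c{1-c^2}-\zeta\right).
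\end{equation}
For a free basis of a free group we would have $Y=0$.

\begin{prop}\label{prop:main}
Under $(*)_\rho$, we have
\[ c/t=1+O_*(\epsilon)\qquad\text{and}\qquad Y=\sum_n4n\,r_n\,t^{2n+2}+O(\rho^{1/3}\epsilon). \]
\end{prop}

\subsection{Two identities}
In the group algebra, $U=(\Gamma-\zeta\sum_{s\in S}s)^{-1}$. A path that leaves $K$ through $k^{\pm1}$ first returns in the same coset of $L$. So the restriction of $U$ to $K$ is $(\Gamma-J)^{-1}$, where
\[ J=\zeta\sum_{s\in S_K}s+\Sigma \]
and $\Sigma$ is supported on $L$. Similarly, the restriction to $L\times\la k\ra$ is $(\Omega-\zeta k-\zeta k^{-1})^{-1}$ for some $\Omega$ supported on $L$. The restriction to $L$ is then $U_L=(\Omega-\Sigma)^{-1}=(\Omega^2-4\zeta^2)^{-1/2}$. Eliminating $\Omega$, we get
\begin{equation}\label{eq:sigma}
\Sigma=\frac{\sqrt{1+4\zeta^2U_L^2}-1}{U_L}=2\zeta^2U_L-2\zeta^4U_L^3+\cdots,\qquad 2\zeta\,U(k)=(\Sigma U_L)(1).
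\end{equation}
Next let $H\subset K$ contain $1$ but not $g$, and let $P$ be the projection onto functions supported on $H$. On $K$ we have $[P,U]=U[P,J]U$, that is,
\begin{equation}\label{eq:wall}
U(g)=\sum_{y_1,y_2\in K}\big(\mathbf 1_H(y_1)-\mathbf 1_H(y_2)\big)\,U(y_1)\,J(y_1^{-1}y_2)\,U(y_2^{-1}g).
\end{equation}
We usually take for $H$ one side of a wall.

\subsection{Weights}
Let $g$ be a geodesic with $j$ light edges. List the letters of its heavy edges in order, and let $f_1,\dots,f_m$ be the factors of this word. Put
\[ \chi(g)=t^j\prod_iU(f_i),\qquad \pi(g)=j+\max(m-1,0), \]
\[ \Lambda(g)=\frac{A^{\pi(g)}}{(1+\pi(g))^{5}},\qquad \la g\ra=A^{2\pi(g)}\,|\chi(g)^2|, \]
where $A$ is an absolute constant chosen in Lemma \ref{lem:boot}. Heavy walls never cross, so these quantities depend only on the endpoints of $g$. Also $\pi$ is additive under geodesic concatenation, up to an error of $1$. For $g\in K$, the ratio $U(g)/\chi(g)$ is a power series, since $G$ retracts onto $K$. We will prove:
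\begin{itemize}[leftmargin=10mm]
\item[(A)] The logarithms of $\zeta/t$, of $U(x)/t$ for $x\in X$, and of $U(ff')/(U(f)U(f'))$ for pure $ff'$, have norm at most $\sqrt\rho$.
\item[(B)] $\|U(g)/\chi(g)\|\le\Lambda(g)$ for all $g\in K$.
\end{itemize}
Until Lemma \ref{lem:boot} we assume (A). Then $\chi$ is multiplicative under geodesic concatenation up to a factor that, like its inverse, has norm at most $2$. Also $(\chi(g)/t^{|g|})^{\pm1}$ has norm at most $2^{|g|}$.

By (A), $\Phi$ is additive up to $O(\sqrt\rho)$ on codes of even length. The definition of $t$ then gives $\E\Phi=O(\sqrt\rho)$ for all $l$. We also have $\Delta_j=O(\sqrt\rho)j^{-\kappa}\rho^{-j}$. Consider $w\in W$ of length $n$ and code $u$. Use balance for $j\le l^{1/3}$, and flip all the bits for larger $j$. This gives
\[ |\Phi_j(u)|=O(\rho^{1/3})\min(j^3,n)\,j^{-\kappa}\rho^{-j}. \]
The sequence $\min(j^3,n)j^{-\kappa}$ is summable and doubling, uniformly in $n$. So $e^{2\Phi(u)}-1$ satisfies the same bound. Splitting at $j=m/2$ shows that
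\[ \sum_{2n+2+j=m}n^{-\kappa}\min(j^3,n)\,j^{-\kappa}=O(m^{-\kappa}). \]
Consequently, if $m_w\ge0$ and $\sum_{|w|=n}m_w\le Mnr_n$ for all $n$, then
\begin{equation}\label{eq:bal}
\sum_wm_wt^{2|w|+2}=O(M\epsilon),\qquad \sum_wm_wt^{2|w|+2}\,|e^{2\Phi(u)}-1|=O(M\rho^{1/3}\epsilon).
\end{equation}
Note that $\chi(w)^2=t^{2|w|}e^{2\Phi(u)}(1+O(\sqrt\rho))$. Let $\#_f$ count the occurrences of a nonempty pure word $f$. Since the codes are spread,
\begin{equation}\label{eq:spread}
\sum_{w\in W^{\pm1}}|\chi(w)^2|=O_*(\epsilon/p),\qquad \sum_{w\in W^{\pm1}}\#_f(w)\,|\chi(w)^2|=O_*(\epsilon)\,\rho_0^{20|f|}.
\end{equation}

\subsection{Sums over loops}

\begin{lemma}\label{lem:loops}\leavevmode
\begin{enumerate}[label={\normalfont(\alph*)},leftmargin=8mm]
\item The sum of $\la b\ra$ over geodesic paths $b$ from a vertex $y\in\Cc$ to $o$ is $O(1)$. It is $O(2^{-\dep y})$ if $y\in\Wc$.
\item The sum of $\#_f(\ell)\la\ell\ra$ over all loops is $O_*(\epsilon)\rho_0^{20|f|}$.
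\item The sum of $|\ell|\,\la\ell\ra$ over loops outside $W^{\pm1}$ is $O_*(\epsilon^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first treat paths in $\Wc$. Append a word $w\in W^{\pm1}$ to a reduced word, and suppose that the part $f$ that cancels is pure. Up to a bounded factor, $\chi^2$ is multiplied by $\chi(w)^2U(f)^{-4}$, and $\pi$ grows by $O(1)$. The word to which we append leaves one candidate $f$ of each length. By \eqref{eq:spread}, the sum of these multipliers over $w$ has norm at most
\[ \sum_{j\ge0}(2/\rho)^{4j}\rho_0^{20j}\,O_*(\epsilon)=O_*(\epsilon). \]
So we may sum over successive tuning words, each costing a factor $O_*(\epsilon)$.

A reduced path from $y$ to $o$ is obtained in this way from one of at most two paths running along a single tuning word. This gives (a). For (b), first sum over the tuning word containing the marked occurrence, then append words on both sides. For (c), mark one edge and note that at least one word is appended.

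A general path with ends in $\Wc$ alternates between detours and paths in $\Wc$. Given the label of a detour, its endpoints have at most three possible positions, by Lemma \ref{lem:detour}(b). Prolong the adjacent paths in $\Wc$ to $o$ along shortest paths, and reduce. For a detour of length $j$, this changes them by $O(j/p)$ letters, by Lemma \ref{lem:detour}(a). The cost is $\rho^{-O(j/p)}$, which also covers any loss of letters from a marked occurrence. By Lemma \ref{lem:detour}(c), each detour then contributes a factor at most
\[ \sum_{j\ge p}O(1)^j\rho^{2j-O(j/p)}=O_*(2^{-p}), \]
even if one of its edges is marked. Finally, for $y\notin\Wc$, the initial piece of a detour contributes $O(1)$ by Lemma \ref{lem:detour}(c).
\end{proof}

For a nonempty label $\mu$, let $T(\mu)$ be the sum of $A^{2\pi(a)+2\pi(b)}|\chi(a)^2\chi(b)^2|$ over all pairs $(a,b)$ such that $a\mu b$ labels a loop.

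\begin{lemma}\label{lem:tails}\leavevmode
\begin{enumerate}[label={\normalfont(\alph*)},leftmargin=8mm]
\item If $\mu$ is heavy with at most four factors, then $T(\mu)=O_*(\epsilon)2^{-|\mu|}$.
\item For any $\mu$ and any pure words $f,f'$, the sum of $T(h\mu h')$ over suffixes $h$ of $f$ and prefixes $h'$ of $f'$ is $O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{lem:loops}(b) to the longest factor of $\mu$ and divide by $\chi(\mu)^2$. The result is $O_*(\epsilon)\rho_0^{5|\mu|}(2/\rho)^{2|\mu|}$.

For (b), separate the cases where $h$ or $h'$ is empty. In the other cases, move one of its letters into $\mu$. Then the number of factors no longer varies, and if (a) applies we are done.

Otherwise $\mu$ has a light edge or at least five factors. Prolong it along the loop until both ends lie in $\Wc$. The sum over these prolongations is $O(1)$ by Lemma \ref{lem:detour}(c). The prolonged label has at most three positions, by Lemma \ref{lem:detour}(b) or (W2). It remains to sum over $a$ and $b$ with Lemma \ref{lem:loops}(a). If $h$ or $h'$ is still nonempty, it runs inside $\Wc$, since consecutive heavy edges meet only there. Along a pure path the depth takes each value at most twice, so the sums over $h$ and $h'$ are bounded too.
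\end{proof}

\begin{lemma}\label{lem:master}\leavevmode
\begin{enumerate}[label={\normalfont(\alph*)},leftmargin=8mm]
\item For $g\in L$, we have $\sum_{y\in L}\Lambda(y)\Lambda(y^{-1}g)\,|\chi(y)\chi(y^{-1}g)/\chi(g)|=O(\Lambda(g))$.
\item Let $g\in K$, and fix a wall separating $1$ from $g$. Sum over pairs $(y_1,y_2)$ separated by this wall with $\ell=y_1^{-1}y_2\in L\cup S_K$. Then
\[ \sum\Lambda(y_1)\Lambda(\ell)\Lambda(y_2^{-1}g)\left|\frac{\chi(y_1)\chi(\ell)\chi(y_2^{-1}g)}{\chi(g)}\right|=O(\Lambda(g)). \]
The pairs with $\ell\in S_K$ that are not forward edges of $[1,g]$ contribute $O(\rho^2\Lambda(g))$. If $g$ is pure, the pairs that are not edges of $[1,g]$ contribute $O_*(\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put two vertices of $[1,g]$ in the same \emph{class} if they lie beyond the same light walls and their heavy positions fall in the same factor. A position between two factors is assigned to the first. Each class is a path with a pure label, along which $\pi$ changes by at most $1$. No three walls cross pairwise, so the light walls form two chains. Hence at most $O(j^3)$ classes lie within $\pi$-distance $j\ge1$ of a given one.

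Now cut $g$ at one or two classes, and multiply the numbers $(1+\pi)^{-5}$ of the resulting pieces. One piece has $\pi\ge\pi(g)/3-1$, and the sums over the others converge. Thus
\begin{equation}\label{eq:classes}
\sum_{\text{classes}}\ \prod_{\text{pieces}}(1+\pi)^{-5}=O\big((1+\pi(g))^{-5}\big),
\end{equation}
with a constant independent of $A$.

(a) Let $m$ be the gate of $y$ in $[1,g]$, and $b$ a geodesic from $m$ to $y$. The ratio of the $\chi$'s is $\chi(b)^2$, up to a bounded factor. By Lemma \ref{lem:loops}(a), the sum of $\la b\ra$ over all $m$ in one class and all $b$ is $O(1)$. Apply \eqref{eq:classes}.

(b) Let $m_i$ be the gate of $y_i$ in $[1,g]$, and $m_i'$ the gate of $m_i$ in $[y_1,y_2]$. A wall separating these two intervals crosses every wall that meets both. So the four gates span a product $[m_1,m_2]\times\tau$, where the path $\tau$ runs along our wall. Write $\ell=a\mu b$, cutting at $m_1'$ and $m_2'$. Let $\mu_-$ be the part of $[m_1,m_2]$ that runs backwards along $[1,g]$. Counting walls, the ratio of the $\chi$'s is
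\[ \chi(a)^2\chi(b)^2\chi(\tau)^2\chi(\mu_-)^2 \]
up to a bounded factor, and the exponents $\pi$ add up accordingly. We have $\|\la\mu_-\ra\|\le1$, and $\la\mu_-\ra=O(\rho^2)$ if $\mu_-$ is nontrivial.

If $\tau$ is nontrivial, it ends on the skeleton. Indeed, $[y_1,y_2]$ is a union of old cells and skeleton edges, and walls branch only on the skeleton. Between two visits to the skeleton, $\tau$ crosses either $p$ light edges, with $O(p)$ choices, or one heavy edge, with at most two choices. So the sum of $\la\tau\ra$ over nontrivial $\tau$ is $O(\rho^2)$. It is $O(2^{-p})$ if $g$ is pure.

Fix the classes of $m_1$ and $m_2$. If they coincide, cut the class in two at our wall. If they differ, at most one wall crosses both, and we cut them there. For trivial $\tau$, the labels $\mu$ then range over a family as in Lemma \ref{lem:tails}(b). For nontrivial $\tau$, the interval $[m_1,m_2]$ contains no pure path of length $2$, so there are $O(1)$ choices for $(m_1,m_2)$, and $\tau$ determines $\mu$. In both cases the sum for the two classes is $O(1)$. For $\ell\in S_K$ the argument is the same with $a,b$ trivial. Apply \eqref{eq:classes}. If $g$ is pure, use Lemma \ref{lem:tails}(a) instead.
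\end{proof}

\subsection{Closing the estimates}

\begin{lemma}\label{lem:boot}
Statements {\normalfont(A)} and {\normalfont(B)} hold.
\end{lemma}

\begin{proof}
We prove them modulo $t^j$, by induction on $j$. Every term in Lemma \ref{lem:master} is a nonnegative power of $t$ times a product of series controlled by (A). We may replace these series by their truncations, so that lemma holds modulo $t^j$ whenever (A) does.

Assume (A) and (B) modulo $t^{j-1}$. By \eqref{eq:sigma} and Lemma \ref{lem:master}(a),
\begin{equation}\label{eq:sigma2}
\frac{\Sigma(\ell)}{\zeta^2\chi(\ell)}=\frac{2U(\ell)}{\chi(\ell)}+O(\rho^2\Lambda(\ell))
\end{equation}
to the same order. Divide \eqref{eq:wall} by $\chi(g)$. Apart from the forward edges of $[1,g]$, every term has a factor $t^2$, so the hypothesis controls it modulo $t^j$. Lemma \ref{lem:master}(b) gives, modulo $t^j$,
\begin{equation}\label{eq:forward}
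\frac{U(g)}{\chi(g)}=\sum_{(y_1,y_2)}\frac{U(y_1)\,\zeta\,U(y_2^{-1}g)}{\chi(g)}+O(\rho^2\Lambda(g)),
\end{equation}
summed over the forward skeleton edges of $[1,g]$ that cross the wall.

For a pure word $g=fxf'$, this says $U(fxf')=\zeta U(f)U(f')(1+O(\rho^2))$. Together with the definition of $t$, it gives (A) modulo $t^j$.

We prove (B) modulo $t^j$ by induction on $\pi(g)$. It is trivial if $\pi(g)=0$. Otherwise choose a light wall or, if there is none, a wall next to the boundary between two factors. Then $\pi(y_1)+\pi(y_2^{-1}g)\le\pi(g)-1$ in \eqref{eq:forward}. By \eqref{eq:classes}, the sum has norm at most $C_3\Lambda(g)/A$, with $C_3$ independent of $A$. Take $A=2C_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $\lambda=\zeta+\cdots$ solve $\lambda=\zeta(1-\lambda^2)$. For pure $fx$, equation \eqref{eq:wall} and the last part of Lemma \ref{lem:master} give
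\[ U(fx)\big(1+\zeta U(x)+O_*(\epsilon)\big)=\zeta\,U(f). \]
Taking $f$ empty, we get $U(x)=\lambda(1+O_*(\epsilon))$. Then $U(fx)/U(f)=\lambda(1+O_*(\epsilon))$, and so $t=\lambda(1+O_*(\epsilon))$. We now estimate $t\,(U(s)-\lambda)$ for each kind of generator.

\emph{The letter $k$.} Replacing $U_L$ by $1$ in \eqref{eq:sigma} would give $U(k)=\lambda$. The difference is controlled by the sum of $\la\ell\ra$ over nontrivial loops. This is $O_*(\epsilon/p)$ by \eqref{eq:spread} and Lemma \ref{lem:loops}(c).

\emph{Light generators.} Let $s$ be the edge $v_iv_{i+1}$ of a subdivided edge $v_0\dots v_p$. By symmetry, assume $i<p/2$. Apply \eqref{eq:wall} to $g=s$, where the complement of $H$ consists of the elements whose gate in this sheet is one of $v_{i+1},\dots,v_{p-1}$. The edge $s$ contributes $\zeta(1-U(s)^2)$. The edge $v_{p-1}v_p$ contributes $O(2^{-p})$, by (B). Any other term comes from a loop that changes sheet at one of these vertices, and hence runs along an attached circle. The geodesics from $s$ to its ends follow the subdivided edge and then the loop, so Lemma \ref{lem:loops}(c) applies. We get $U(s)-\lambda=O_*(\epsilon^2)$.

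\emph{Heavy generators.} Apply \eqref{eq:wall} to $g=x$. The edge $x$ contributes $\zeta(1-U(x)^2)$. The terms with $\tau$ nontrivial, and those with $\ell\in L\setminus W^{\pm1}$, contribute $O_*(\epsilon^2)$. Each factorization $w=axb$ of a word $w\in W^{\pm1}$ contributes
\[ \Sigma(w)\big(U(a)U(b)-U(ax)U(xb)\big). \]
By \eqref{eq:forward} and induction, $U=\chi\cdot(1+O(\sqrt\rho))$ on words of $F(X)$ with at most $q+1$ factors. By \eqref{eq:sigma2}, the contribution is therefore $2t^{2|w|+1}e^{2\Phi(u)}(1+O(\sqrt\rho))$. A word of length $n$ and its inverse have $2n$ factorizations in all. So \eqref{eq:bal} yields
\[ t\sum_{s\in S}(U(s)-\lambda)=\sum_n4n\,r_nt^{2n+2}+O(\rho^{1/3}\epsilon), \]
the other errors being smaller because $p$ is large. The left side is $2d\,t\,(c-\lambda)$. This gives the estimate for $c/t$. Since $\zeta=\lambda/(1-\lambda^2)$, we also have $Y=2d\,t\,(c-\lambda)(1+O(\rho^2))$.
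\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{The target}
Define
\[ V(c)=1+p^{-100}\sum_{j>p}\left|\binom\kappa j\right|(c/\rho_0)^{2j}. \]
Up to a polynomial, this is a multiple of $(1-c^2/\rho_0^2)^\kappa$, so it is algebraic. Since $4^j\binom\kappa j\in\Z$, we have $V\in1+4\Z[[c]]$. Moreover
\[ 2d\,cV'(c)=\sum_{n\ge p}(4n+4)\,\omega_n(\rho_0)\,c^{2n+2}. \]
Let $\Gamma^*(z)\in\Z[[z^2]]$ be the algebraic series with parametrization
\[ \zeta=\frac c{1-c^2}-\frac{V'(c)}{V(c)},\qquad\Gamma^*=1+2d\,\zeta c,\qquad z=\zeta/\Gamma^*. \]
In the notation of \eqref{eq:cY}, it solves $Y=2d\,cV'/V$. The choice $V=1$ gives the Green series of the free group $F_d$, so $\Gamma\equiv\Gamma^*\pmod{z^{2p+2}}$. If $\Gamma\equiv\Gamma^*\pmod{z^m}$, then expanding \eqref{eq:cY} to first order shows that the series $c,Y$ of the group satisfy
\begin{equation}\label{eq:defect}
2d\,\frac{cV'(c)}{V(c)}-Y\equiv(\Gamma^*_m-\Gamma_m)\,t^m\pmod{t^{m+1}}.
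\end{equation}

\begin{lemma}\label{lem:integer}
If $\Gamma\equiv\Gamma^*\pmod{z^m}$, then $2m$ divides $\Gamma_m^*-\Gamma_m$.
\end{lemma}

\begin{proof}
Put $Z=\exp\sum_{j\ge1}\Gamma_jz^j/j$, and define $Z^*$ and $Z^{\rm free}$ likewise. As $G$ is torsion-free, $Z=\prod_j(1-z^j)^{-n_j}$, where $n_j$ counts the primitive cyclic words of length $j$ that are trivial in $G$. Inversion pairs these words off, except for those of the form $vv^{-1}$, which are freely trivial. So $Z/Z^{\rm free}$ is a square in $1+z\Z[[z]]$.

On the other hand,
\[ Z^*=\frac{(1-c^2)^d\,V(c)^{2d}}{1-2dzc}. \]
Indeed, the partial derivative of the right side in $c$ vanishes along the parametrization, and applying $z\,\partial_z\log$ gives $\Gamma^*-1$. As $V\equiv1\pmod4$, we get $Z^*/Z^{\rm free}\in1+4z\Z[[z]]$, and every such series is a square. So $Z^*/Z$ is a square, and its coefficient $(\Gamma^*_m-\Gamma_m)/m$ is even.
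\end{proof}

\begin{lemma}\label{lem:compose}
Assume $(*)_\rho$, and that $c=\rho_0$ at $t=\rho$. Then
\[ 2d\,\frac{cV'(c)}{V(c)}=\sum_{n\ge p}(4n+4)\,\omega_n(\rho)\,t^{2n+2}+O_*(p^2\epsilon^2). \]
\end{lemma}

\begin{proof}
Put $\eta=(t/\rho)^2$ and $\xi=(c/\rho_0)^2$. By Proposition \ref{prop:main}, $\xi=\eta\,(1+O_*(\epsilon))$, and $\xi=1$ at $\eta=1$. Let $\mathcal D$ be the space of series $\sum E_j\eta^j$ with $E_j=O(j^{1-\kappa})$ and $E_j-E_{j-1}=O(j^{-\kappa})$. It is a Banach algebra: split a convolution in the middle, and let the difference fall on the factor with the larger index.

We have $1-\xi=(1-\eta)(1+E)$, where $E=(\eta-\xi)/(1-\eta)$. As $\eta-\xi$ vanishes at $1$, the series $E$ has norm $O_*(\epsilon)$ in $\mathcal D$. Since $(1-\eta)^{\kappa-2}\in\mathcal D$, we get
\[ (1-\xi)^{\kappa-1}-(1-\eta)^{\kappa-1}=(1-\eta)\cdot(1-\eta)^{\kappa-2}\big((1+E)^{\kappa-1}-1\big)=O_*(\epsilon). \]
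Now $2d\,cV'$ is $-4\epsilon\kappa\,\xi(1-\xi)^{\kappa-1}$ with its terms of degree at most $p$ in $\xi$ removed. Replacing $\xi$ by $\eta$ in those terms costs $O_*(p^2\epsilon^2)$. In the same way $V(c)=1+O(\epsilon)$.
\end{proof}

\subsection{The program}
Consider the following procedure, with a program $e$ as parameter. It computes $\K$, $p$ and $\Gamma^*$ from $e$. Then it runs through the stages $n=p,p+1,\dots$
\begin{enumerate}[label=(\arabic*),leftmargin=8mm]
\item Apply Lemma \ref{lem:compute} to the words printed so far. Let $\Gamma'$ be the number of trivial words of length $2n+2$ that it lists, and put $r_n=(\Gamma^*_{2n+2}-\Gamma')/(4n+4)$.
\item Let $c_n$ be the truncation of $c(t)$ at degree $n^{1/3}$. Search for a rational number $\rho_n\in[0.9\rho_0,1.1\rho_0]$ such that
\[ |c_n(\rho_n)-\rho_0|\le\rho_0/n\qquad\text{and}\qquad\tfrac12\omega_j(\rho_n)\le r_j\le2\omega_j(\rho_n)\quad(p\le j\le n). \]
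\item Search for a spread set of $r_n$ balanced codes not used before, and print the corresponding tuning words of length $n$.
\end{enumerate}
By Lemma \ref{lem:local}, both $c_n$ and the balance condition can be computed from the list in (1). If a search fails, nothing more is printed.

By Kleene's recursion theorem, some program $e$ prints the same list as the procedure with parameter $e$. Fix it, and let $(G,S)$ be the associated group. The input to Lemma \ref{lem:compute} is then always correct. So if stage $n$ is completed, we have $\Gamma_{2n+2}=\Gamma^*_{2n+2}$.

\subsection{Conclusion}
Suppose that some stage $n$ is reached but not completed. Then $W$ consists of the words printed earlier, and $\Gamma\equiv\Gamma^*\pmod{z^{2n+2}}$. We keep the name $r_n$ for the number computed in step (1). It is an integer by Lemma \ref{lem:integer}.

Put $\rho'=\rho_{n-1}(1+3/n)$, or $\rho'=1.1\rho_0$ if $n=p$. Then $(*)_{\rho'}$ holds, because $2e^6<10^4$. By Proposition \ref{prop:main}, on the interval $[0,\rho']$ the function $c(t)$ has derivative $1+O_*(\epsilon)$, and it differs from $c_{n-1}$ and $c_n$ by $O_*(\epsilon n^{-3/2})$. The condition checked at stage $n-1$ now gives $c(\rho')>\rho_0$, which is also clear if $n=p$. So $c(\rho)=\rho_0$ for some $\rho\le\rho'$, and $\rho=\rho_0(1+O_*(\epsilon))$. In particular $(*)_\rho$ holds.

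Insert Proposition \ref{prop:main} and Lemma \ref{lem:compose} into \eqref{eq:defect}, with $m=2n+2$. Comparing the coefficients of $t^{2j+2}$, we find
\[ r_j=\big(1+O(\rho^{1/3})\big)\,\omega_j(\rho)\qquad\text{for all }p\le j\le n. \]
Hence any rational number close enough to $\rho$ passes step (2). Also $\rho_0^{-n}\le r_n\le\rho_0^{-3n}$, so step (3) succeeds by Lemma \ref{lem:codes}. This is a contradiction.

Every stage is therefore completed, and $\Gamma=\Gamma^*$ is algebraic. The other properties of $G$ are given by Lemma \ref{lem:group}. \qed

\section{Final remarks}

\subsection{Other generating sets}
The construction fits a single generating set, and Corollary 2 shows that the property is lost for others. It leaves open whether a group must be virtually free when \emph{all} of its Green series are algebraic.

\subsection{Smaller classes of groups}
Our group contains $\Z^2$, and the proof depends on a finitely generated subgroup that can simulate an arbitrary program. We do not know whether a one-ended hyperbolic group, or a one-ended linear group, can have an algebraic Green series.

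\end{document}
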